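\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Tc}{\mathcal T}

\title{The Godunov and Lax--Friedrichs schemes can miss the vanishing
viscosity solution for arbitrarily small data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We answer in the negative the question whether the Godunov and Lax--Friedrichs
schemes converge to the vanishing viscosity solution for every strictly
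hyperbolic system of conservation laws and all data of small total variation.
We construct one smooth $2\times2$ system with the following property. For
either scheme and for every mesh ratio allowed by the strict CFL condition,
there are arbitrarily weak shocks, satisfying the strict Lax and Liu conditions,
which the scheme propagates at a wrong speed. The numerical solutions remain
uniformly small, but no subsequence tends to the exact solution, even weakly.
The failure also occurs for smooth compactly supported data. One field of the
system is linearly degenerate and the other has a single nondegenerate
inflection. The proof combines the stability of the scalar scheme with the
smoothing due to numerical damping, on the two sides of a threshold which depends
on the distance from the shock speed to a rational number.
\end{abstract}

\section{Introduction, main results and notations}

Our subject is the approximation by finite differences of the Cauchy problem
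\begin{equation}\label{cl}
\partial_tU+\partial_xf(U)=0,\qquad U_{|t=0}=U_0,\qquad x\in\R .
\end{equation}
The system is strictly hyperbolic, that is, $Df(U)$ has real and distinct
eigenvalues. For $U_0$ of small total variation, Bianchini and Bressan \cite{BB}
proved that the solutions of
\begin{equation}\label{visc}
\partial_tU+\partial_xf(U)=\nu\,\partial_x^2U
\end{equation}
converge as $\nu\to0$, with no further assumption on the smooth flux $f$. The
limit is the only weak solution of small variation whose shocks satisfy Liu's
condition \cite{BDL}.

Two of the oldest methods for computing it are the schemes of Lax--Friedrichs
\cite{Lax} and Godunov \cite{Go}. With the mesh ratio $\lambda=\Delta t/\Delta x$
kept fixed, the first one reads
\begin{equation}\label{LF}
U_j^{m+1}=\tfrac12\bigl(U_{j-1}^m+U_{j+1}^m\bigr)
-\tfrac\lambda2\bigl(f(U_{j+1}^m)-f(U_{j-1}^m)\bigr).
\end{equation}
When all characteristic speeds are positive, as will be the case here, the second
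one is
\begin{equation}\label{God}
U_j^{m+1}=U_j^m-\lambda\bigl(f(U_j^m)-f(U_{j-1}^m)\bigr).
\end{equation}
Whether these schemes converge to the solution of \eqref{cl} for general systems
and small data is a long-standing open problem; see \cite[Section 3]{Br}.

Convergence is known for scalar laws \cite{CM} and for systems whose wave curves
are straight lines \cite{LT,BJ}. Compensated compactness gives convergent
subsequences for genuinely nonlinear $2\times2$ systems with uniform bounds
\cite{DP,DCL}. For general systems the solution of \cite{BB} is the limit of the
semidiscrete upwind scheme \cite{Bi03} and of the Jin--Xin relaxation
\cite{Bi06}; see \cite{HJ} for recent bounds with nonlinear viscosity.

On a fully discrete grid the arithmetic nature of the shock speed comes into
play. Profiles of weak genuinely nonlinear shocks have been built for rational
\cite{MR} and Diophantine \cite{LY} speeds; see the survey \cite{Se}. Near a
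rational speed a shock emits slowly decaying oscillations, which are familiar
from computations of slow shocks \cite{Ro,JL}. Baiti, Bressan and Jenssen
\cite{BBJ} showed that these oscillations can increase the total variation of
Godunov approximations by an arbitrarily large amount. Their work is the closest
to ours. It rules out a proof of convergence by $BV$ bounds, but not convergence
itself: their system is triangular, so that the oscillations never act on the
shock.

We show that, when they do act on it, they can change its speed by an amount
independent of $\Delta x$. The method has a parallel in the study of the Newtonian limit
of Oldroyd fluids by Molinet and Talhouk \cite{MT}. They cut the solution at a
frequency tied to the small parameter. One part is controlled by the stability of
a simpler problem, and the other by a damping term which also serves to gain
regularity. Our small parameter is the distance $\omega$ from the shock speed, in
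grid units, to a rational number. The two corresponding ingredients are:
\begin{itemize}
\item the stability of the scalar scheme in the maximum norm, after summation in
space, which describes the last $T$ time steps, where $T$ is slightly larger than
$\omega^{-2}$;
\item the numerical damping of the frequencies above $T^{-1/2}$, which smooths
out everything that was emitted earlier.
\end{itemize}
Together they give an estimate which is uniform in time and requires no bound on
the total variation. We know of no earlier example in which \eqref{LF} or
\eqref{God} fails to converge to the solution of \cite{BB} for arbitrarily small
data.

\subsection{Notations}

We initialize the schemes with the averages of $U_0$ over the cells
$[j\Delta x,(j+1)\Delta x[$. The function $U_\Delta$ equals $U_j^m$ on
$[m\Delta t,(m+1)\Delta t[\times[j\Delta x,(j+1)\Delta x[$. The vanishing
viscosity solution is denoted by $\Sigma_tU_0$. We write $x^+=\max(x,0)$ and, for
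a sequence $a=(a_k)_{k\in\Z}$,
\[
\nabla a_k=a_k-a_{k-1},\qquad \|a\|=\sup_k|a_k| .
\]
The letters $c$ and $C$ stand for positive constants, whose dependence on the
parameters is specified in Section 2.

\subsection{Main results}

Let $U=(u,v)$, with $|u|<1/2$ and $v\in\R$. We consider fluxes of the form
\begin{equation}\label{flux}
f(u,v)=\bigl(u+u^3-S(u,v),\ 2v+G(u)\bigr),
\end{equation}
where $S$ and $G$ are small, smooth and nonnegative, and
\begin{equation}\label{supp}
S(u,v)=0\ \text{ if }u\ge0\text{ or }v=0,\qquad G(u)=0\ \text{ if }u\le0 .
\end{equation}
Since $G'\partial_vS=0$, the characteristic speeds are
$\lambda_1=1+3u^2-\partial_uS$ and $\lambda_2=2$. Thus $0<\lambda_1<\lambda_2$,
and the strict CFL condition is $0<\lambda<1/2$.

\begin{theorem}\label{main}
There exist $S,G\in C^\infty$ as above, arbitrarily small in the $C^\infty$
topology, with the following property. Choose either scheme \eqref{LF} or
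\eqref{God}, any $\lambda\in\,]0,1/2[$ and any $\delta>0$. Then there are states
$U_-\ne U_+$, with $|U_\pm|\le\delta$, and speeds $s<s'$ such that, for the
Riemann datum $U_0=U_-\mathbf 1_{x<0}+U_+\mathbf 1_{x>0}$:
\begin{enumerate}
\item[(i)] $\Sigma_tU_0=U_0(\cdot-st)$, and this shock satisfies the Lax and Liu
conditions with strict inequalities;
\item[(ii)] $|U_\Delta|\le\delta$ everywhere and, with $C$ independent of $t$ and
$\Delta x$,
\begin{equation}\label{fast}
\int_{-\infty}^{s't}|U_\Delta(t,x)-U_-|\,dx\le C\,\Delta x
\qquad\text{for all }t\ge0 .
\end{equation}
\end{enumerate}
In the wedge $st<x<s't$ the exact solution equals $U_+$, whereas $U_\Delta$ tends
to $U_-$ as $\Delta x\to0$. Hence no subsequence of $U_\Delta$ converges to the
exact solution in the sense of distributions.
\end{theorem}

The discontinuity of the datum is not responsible for this.

\begin{cor}\label{smooth}
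For the same system, either scheme, any $\lambda\in\,]0,1/2[$ and any $\delta>0$,
there are $U_0\in C_c^\infty(\R)$ with total variation at most $\delta$ and $t>0$
such that
\[
\liminf_{\Delta x\to0}\|U_\Delta(t)-\Sigma_tU_0\|_{L^1}>0 .
\]
\end{cor}

\begin{rem}
By the Lax--Wendroff theorem, every almost everywhere limit of $U_\Delta$ is a
weak solution of \eqref{cl}. Theorem \ref{main} shows that it cannot be the
admissible one. We do not identify the limit points further. The gap $s'-s$ that
we obtain is positive but extremely small.
\end{rem}

\begin{rem}
The second field is linearly degenerate. The construction gives
$|\partial_u^2S|\le8|u|^3$, so the first field is genuinely nonlinear outside the
line $u=0$, where it has a nondegenerate inflection. This inflection is essential
to the proof. We do not settle the convergence problem in the narrower class of
systems whose fields are all genuinely nonlinear or linearly degenerate.
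\end{rem}

\subsection{Sketch of the proof of Theorem \ref{main}}

We use grid units and neglect logarithmic factors. For $S=0$, the jump of $u$ from
$2\e$ to $-\e$ is a shock which is characteristic on its right. We adjust $\e$ so
that its speed is $\sigma=p/q+\omega$. Such a shock is very sensitive to a
perturbation of the flux ahead of it. A virial inequality will show that it must
travel faster than $\sigma$ if
\begin{equation}\label{heur}
R\sum_{\text{distance to the shock}\ \simeq R}S(u_k,v_k)\gg1
\end{equation}
for some length $R$ and for a fixed proportion of the times.

The position of the shock relative to the grid changes on the time scale
$1/\omega$. Through $G$, the shock therefore emits a $v$-wave of wavelength
$1/\omega$ and amplitude $\omega$, which survives over distances
$R\ll\omega^{-2}$. If $S\simeq\gamma v^2$, the left-hand side of \eqref{heur} is
$\gamma R^2\omega^2$. So a coupling $\gamma$ slightly larger than $\omega^2$ is
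enough.

Such a coupling is tiny in any given $C^k$ norm. We can even truncate it so that
$\sup S\ll1/T\ll\omega^2$. During $T$ steps $u$ then follows the scalar scheme,
which allows us to estimate the emitted wave from below. The older part of $v$ has
been damped to the size $T^{-1/2}\ll\omega$ and cannot cancel it. The resulting
lower bound on the speed does not depend on the right state, so it also applies to
nearby noncharacteristic shocks. We repeat the construction on a sequence of scales
$\e\to0$.

\section{Proof of Theorem \ref{main}}

We first recall the part of the theory of Bianchini and Bressan that we use
(\cite[Theorem 1 and Sections 13--14]{BB}; for the last assertion see also
\cite{BDL}).

\begin{theorem}\label{thBB}
Let $f$ be smooth and strictly hyperbolic near $0$. There are
$\delta_0,\beta,C>0$ such that, if $\|U_0\|_{L^\infty}+TV(U_0)\le\delta_0$, the
solution of \eqref{visc} with datum $U_0$ converges in $L^1_{\rm loc}$ to a weak
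solution $\Sigma_tU_0$ of \eqref{cl}. For two such data,
\begin{equation}\label{stab}
\int_{x_1}^{x_2}|\Sigma_tU_0-\Sigma_tU_0'|\,dx
\le C\int_{x_1-\beta t}^{x_2+\beta t}|U_0-U_0'|\,dx .
\end{equation}
If $U_0$ is a single shock of speed $s$ satisfying Liu's condition, then
$\Sigma_tU_0=U_0(\cdot-st)$.
\end{theorem}

Liu's condition requires that, along the Hugoniot curve from $U_-$ to $U_+$, the
shock speed is nowhere smaller than $s$.

Both schemes reduce to
\begin{equation}\label{two}
U^{m+1}=U^m-\nabla\bigl(\theta_0U^m+\theta f(U^m)\bigr).
\end{equation}
For \eqref{God} we have $(\theta_0,\theta)=(0,\lambda)$. For \eqref{LF}, each of
the two sequences $k\mapsto U^m_{2k-m}$ and $k\mapsto U^m_{2k-m+1}$ solves
\eqref{two} with $(\theta_0,\theta)=(1/2,\lambda/2)$. In both cases a physical
speed $s$ corresponds to the speed $\theta_0+\theta s$ in \eqref{two}.

Fix an integer $n\ge1$. Let $\e_n=10^{-n}$ and let $q=q_n\ge10\,\e_n^{-3}$ be a
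prime number. The parameters range over the compact set
\begin{equation}\label{par}
\text{either scheme},\qquad \e_n\le\lambda\le\tfrac12-\e_n,\qquad
\e_n\le\e\le\tfrac{11}{10}\e_n,\qquad p\in\{1,\dots,q-1\}.
\end{equation}
We put
\[
h(u)=\theta_0u+\theta(u+u^3),\qquad \sigma=h'(-\e),\qquad
\mu=\theta_0+2\theta,\qquad b=9\theta\e^2 .
\]
As $\e$ varies, $\sigma$ covers a subinterval of $]0,1[$ of length at least $3/q$.
Hence, given the scheme, $\lambda$ and $\omega\in\,]0,1/q[$, we can choose $\e$ and
$p$ so that
\begin{equation}\label{res}
\sigma=p/q+\omega .
\end{equation}
The scales attached to $\omega$ are
\begin{equation}\label{scales}
\kappa=\frac1{3(n+2)},\qquad R=\omega^{-2+\kappa},\qquad
T=\lceil\omega^{-2-\kappa}\rceil,\qquad A=(\log\omega)^2 .
\end{equation}
The constants $c,C$ may depend on $n$ and on the function $G_n$ of Section 2.2.
They are uniform on \eqref{par} and independent of $\omega$. Constants which also
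depend on $\omega$ are written $C_\omega$, and $o(1)$ refers to $\omega\to0$.

\subsection{Estimates on the scalar scheme}

If $w=2\e-3\e z$, then
\begin{equation}\label{cubic}
h(2\e)-h(w)=3\e\bigl(\sigma z+bz(1-z)^2\bigr).
\end{equation}
Let $\Cc$ be the convex set of sequences $Z$ with $0\le\nabla Z\le4/3$. On $\Cc$
we define
\[
\Mc Z=Z-\sigma\nabla Z-b\,\nabla Z\,(1-\nabla Z)^2,\qquad
(\Tc Z)_k=(\Mc^qZ)_{k+p}.
\]
By \eqref{cubic}, if $Z^m=\Mc^mZ^0$, then $w^m=2\e-3\e\nabla Z^m$ solves the scalar
scheme
\[
w^{m+1}=w^m-\nabla h(w^m).
\]
We have $c\le h'\le1-c$ on $[-2\e,2\e]$. So $w^{m+1}_k$ lies between $w^m_{k-1}$
and $w^m_k$. In particular $\Mc$ maps $\Cc$ into itself, and $(w^m_k)^+$ is
nonincreasing in $k$ if this holds at $m=0$. Moreover, for $Z,Z'\in\Cc$,
\begin{equation}\label{mono}
(\Mc Z-\Mc Z')_k=(1-\alpha_k)(Z-Z')_k+\alpha_k(Z-Z')_{k-1},
\qquad c\le\alpha_k\le1-c .
\end{equation}
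Thus $\Mc$ preserves order and is nonexpansive for $\|\cdot\|$.

The first lemma says that the values of an almost periodic solution are separated
near $\e_n$. Its proof uses the $\ell^1$ contraction, as in the theory of scalar
discrete profiles \cite{Je,Se}.

\begin{lemma}\label{sep}
There is $r=r_n\in\,]0,\e_n/100[$, depending only on $n$, with the following
property. Assume \eqref{par} and $|\sigma-p/q|\le r$. Let $Z^0\in\Cc$ be such that
$(w^0)^+$ is nonincreasing and $\|\Tc Z^0-Z^0\|\le r$. Then at most one pair
$(m,k)$ with $0\le m<q$ satisfies $|w^m_k-\e_n|\le6r$.
\end{lemma}

\begin{proof}
Suppose that for a sequence $r\to0$ there are two such pairs $(m,k)$ and $(m',k')$,
with $m\le m'$. The value $w^{m'}_{k'}$ is a convex combination of
$w^m_{k'-q},\dots,w^m_{k'}$. By monotonicity, we can therefore replace $(m',k')$ by
$(m,k+1)$ if $k'>k+q$, and by $(m,k-1)$ if $k'<k$. After translations, $k=0$,
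$|k'|\le q$ and $Z^0_0=0$.

Along a subsequence we obtain a limit with $\sigma=p/q$ and $\Tc Z^0=Z^0$. Since $p$
and $q$ are coprime, $w^m_k=W_{qk-pm}$ for a bounded sequence $W$ such that
\[
W_{j-p}=W_j-h(W_j)+h(W_{j-q}),\qquad W_i=W_{i+l}=\e_n\ \text{ for some $i$ and }l\ne0 .
\]
Let $Q'(w)=wh'(w)$. Then
\begin{align*}
\tfrac12W_{j-p}^2-\tfrac12W_j^2+Q(W_j)-Q(W_{j-q})
&=-\int_{W_j}^{W_{j-q}}\bigl(w-W_j-h(w)+h(W_j)\bigr)h'(w)\,dw\\
&\le-c\,(W_j-W_{j-q})^2 .
\end{align*}
The left-hand side has bounded partial sums. Hence $W_j-W_{j-q}\to0$ as
$|j|\to\infty$. The equation gives $W_j-W_{j-p}\to0$, and so $W_j-W_{j-1}\to0$.

Consequently $d_j=W_{j+l}-W_j$ tends to zero at infinity. It solves
$d_{j-p}=(1-\alpha_j)d_j+\alpha_{j-q}d_{j-q}$ with $0<\alpha_j<1$. The numbers
\[
(1-\alpha_j)|d_j|+\alpha_{j-q}|d_{j-q}|-|d_{j-p}|
\]
are nonnegative and their sum telescopes to zero, so they all vanish. The zero set
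of $d$ is therefore stable under addition of $p$ and of $p-q$. It contains $i$, so it
is all of $\Z$. Thus $W$ is periodic, and hence constant and equal to $\e_n$. Then
$Z^0$ has a constant slope $z\in\,]0,1[$ and $\Tc Z^0-Z^0=-qbz(1-z)^2\ne0$, a
contradiction.
\end{proof}

The second lemma shows that a solution which is roughly a shock becomes almost
periodic. It adapts the $O(j^{-1/2})$ bound on the increments of the iterates of an
averaged nonexpansive map \cite{BaB,CSV} to an orbit which drifts. The use of random
walks for this bound comes from \cite{CSV}.

\begin{lemma}\label{slow}
Assume \eqref{par}, \eqref{res} and that $\omega$ is small. Let $Z^0\in\Cc$ satisfy
$|Z^0_k-k^+|\le C_0A$ for all $k$, and $\nabla Z^0_k=1$ for $k>2T$. Then, with $C$
depending also on $C_0$,
\begin{align}
|Z^m_k-(k-\sigma m)^+|&\le CA &&\text{for }0\le m\le T,\ k\in\Z,\label{near}\\
\|\Tc Z^m-Z^m\|&\le C\omega &&\text{for }m\ge T/2 .\label{per}
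\end{align}
\end{lemma}

\begin{proof}
The sequences $-C_0A$ and $k-\sigma m-C_0A$ are exact solutions. Comparison with them
gives the lower bound in \eqref{near}.

For the upper bound, let $B$ solve
\[
B''=bB'(1-B')^2,\qquad B'(0)=\tfrac12,\qquad B(-\infty)=0 .
\]
Then $0<B'<1$ and $\xi^+-C\log(2+\xi^+)\le B(\xi)\le\xi^++C$. Since
$|(\log B'')'|\le b<1$, we have, with $z=B(\xi)-B(\xi-1)$,
\[
(1-\sigma)B(\xi)+\sigma B(\xi-1)-B(\xi-\sigma)
\le\tfrac18\max_{[\xi-1,\xi]}B''\le bz(1-z)^2 .
\]
So $B(k-\sigma m)$ is a supersolution. By \eqref{mono} the comparison can be
restricted to $k\le4T$, where it gives $Z^m_k\le B(k-\sigma m)+CA$. For $k>4T$ and
$m\le T$ we have $Z_k^m=Z_k^0-\sigma m$. This proves \eqref{near}.

Set $X^i=\Tc^iZ^0$ and $d(i,j)=\|X^i-X^j\|$. By \eqref{near} and \eqref{res},
\begin{equation}\label{rough}
d(i,j)\le CA+q\omega\,(i-j)\qquad\text{for }0\le j\le i\le T/q .
\end{equation}
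By \eqref{mono}, $(\Tc Z-\Tc Z')_k$ is a convex combination of values of $Z-Z'$, in
which $(Z-Z')_k$ has a weight bounded below. Hence
$\Tc=(1-\alpha)\,\mathrm{Id}+\alpha\Nc$, where $\Nc$ is nonexpansive on $\Cc$ and
$\alpha\in\,]0,1[$ depends only on $n$.

Put $V^l=\Nc X^l$ for $l\ge0$ and $V^l=X^0$ for $l<0$. Let $\xi,\xi'$ be independent
random variables, each equal to $l\ge1$ with probability $\alpha(1-\alpha)^{l-1}$.
Iterating $X^{l+1}=(1-\alpha)X^l+\alpha V^l$, we find $X^j=\EE V^{j-\xi'}$ and
\begin{equation}\label{rec}
X^i-X^j=\EE\bigl[\mathbf 1_{\xi\le i-j}\,(V^{i-\xi}-V^{j-\xi'})\bigr],
\qquad i>j\ge0 .
\end{equation}
For $T/q\ge i'>j'$, the norm $\|V^{i'}-V^{j'}\|$ is at most $d(i',j')$ if $j'\ge0$.
If $j'<0$, it is at most $CA+q\omega(i'-j')$, by \eqref{rough}.

Let $j_0=\lfloor T/2q\rfloor$ and $K=\sqrt{j_0}$. Consider the Markov chain $(i,j)$
started at $(j_0+1,j_0)$, with gap $g=i-j$. At each step, $j$ becomes $j-\xi'$, and $g$
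becomes
\[
g'=\mathbf 1_{\xi\le g}\,(g-\xi+\xi') .
\]
Stop at the first step $\tau$ at which $g=0$, $g\ge K$ or $j<0$; clearly
$\tau\le j_0+1$. Repeated use of \eqref{rec}, followed by \eqref{rough}, gives
\[
d(j_0+1,j_0)\le q\omega\,\EE g_\tau+CA\,\PP(g_\tau\ne0).
\]
Since $\xi$ has no memory, $\EE g'=g$. Therefore $\EE g_\tau=1$ and
$\PP(g_\tau\ge K)\le1/K$. Before $\tau$, we have $g'=g+1$ with probability at least
$c$. By convexity, each step then increases the conditional mean of $e^{-g/K}$ by at
least $c/K^2$. Thus $\EE\tau\le CK^2(1-e^{-1/K})\le CK$, and
\[
\PP(j_\tau<0)\le\EE(j_0-j_\tau)/j_0=\EE\tau/(\alpha j_0)\le C/K .
\]
We conclude that $d(j_0+1,j_0)\le q\omega+CA/\sqrt T\le C\omega$. This is \eqref{per}
at $m=qj_0$. It persists for larger $m$, because $\Mc$ is nonexpansive and commutes
with $\Tc$.
\end{proof}

\subsection{Construction of the flux}

Fix smooth functions $\chi,\psi:\R\to[0,1]$ such that $\chi$ is supported in
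$]-2,-1/2[$ and equals $1$ on $[-3/2,-3/4]$, while $\psi$ is supported in $]-2,2[$ and
equals $1$ on $[-1,1]$. For any $n_0\ge1$ we set $G=\sum_{n\ge n_0}G_n$ and
$S=\sum_{n\ge n_0}S_n$, where
\begin{equation}\label{def}
G_n(u)=\gamma_n\,\psi\Bigl(\frac{u-\e_n}{r_n}\Bigr),\qquad
S_n(u,v)=\omega_n^{2+3\kappa}\,\chi\Bigl(\frac u{\e_n}\Bigr)
\frac{v^2}{v^2+\omega_n^{6\kappa}} .
\end{equation}
Here $r_n$ is given by Lemma \ref{sep} and $\kappa=\kappa(n)$ by \eqref{scales}.

The numbers $\gamma_n$ and $\omega_n$ are chosen by induction, starting from
$\omega_{n_0-1}=1$. We first take $\gamma_n>0$, and then
$0<\omega_n<\min(\omega_{n-1},1/q_n)$, so small that
\begin{equation}\label{small}
\|G_n\|_{C^{n+2}}+\|S_n\|_{C^{n+2}}\le\e_n^3\,\omega_{n-1}^3 .
\end{equation}
This is possible because $\|S_n\|_{C^{n+2}}\le C\omega_n$, by the choice of $\kappa$.
We also take $\omega_n$ below the finitely many thresholds required in the rest of this
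section. These depend only on $n$ and $G_n$, so the induction is not circular.

The series converge in every $C^k$, their sums tend to zero in $C^\infty$ as
$n_0\to\infty$, and \eqref{supp} holds. Also $|G'|\le1/10$ and
$|\partial_uS|\le1/10$.

From now on $n\ge n_0$ is fixed, $\omega=\omega_n$, and \eqref{par} and \eqref{res}
hold. For $|u|\le2\e$ the terms of index less than $n$ vanish, so that
\begin{equation}\label{range}
0\le G-G_n\le\omega^3,\qquad S_n\le S\le2\omega^{2+3\kappa},\qquad
S(\pm2\e,v)=G(2\e)=0 .
\end{equation}
We study \eqref{two} for data such that
\begin{equation}\label{data}
v^0=0,\qquad u^0\text{ is nonincreasing},\qquad u^0_k=2\e\ \ (k<0),\qquad
u^0_k=u_+\ \ (k\ge K_0),
\end{equation}
where $u_+\in[-2\e,0]$ and $K_0\ge0$. No constant will depend on these data.

\subsection{Estimate on $u$ and $v$}

Let $(Pa)_k=(1-\mu)a_k+\mu a_{k-1}$. The scheme reads
\begin{equation}\label{uv}
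u^{m+1}=u^m-\nabla\bigl(h(u^m)-\theta S(u^m,v^m)\bigr),\qquad
v^{m+1}=Pv^m-\theta\nabla G(u^m).
\end{equation}

\begin{lemma}\label{apriori}
For all $m\ge0$, we have $|u^m|\le2\e$, the sequence $(u^m)^+$ is nonincreasing, and
\begin{equation}\label{vb}
|v^m|\le2\e-(u^m)^+ .
\end{equation}
\end{lemma}

\begin{proof}
For $|u|\le2\e$ and any $v$, the $u$-derivative of $h-\theta S$ lies in
$[c,\mu-3\theta/4]$. So, for given $v^m$, the value $u^{m+1}_k$ is an increasing
function of $u^m_{k-1}$ and $u^m_k$. If $a=-2\e$ or $0\le a\le2\e$, then
$S(a,\cdot)=0$, and hence
\[
u^{m+1}_k-a=(1-\alpha_k)(u^m_k-a)+\alpha_{k-1}(u^m_{k-1}-a),\qquad0<\alpha_k<1 .
\]
This gives $|u^m|\le2\e$. It also shows that $\{k:u^m_k>a\}$ remains a left half-line
for every $a\in[0,2\e[$, which is the second assertion.

Let $a^m=(u^m)^+$. By monotonicity,
\[
a^{m+1}\le a^m-\nabla h(a^m)\le Pa^m-\tfrac34\theta|\nabla a^m| .
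\]
Since $|\nabla G(u^m)|\le|\nabla a^m|/10$, we obtain
$|v^{m+1}|+a^{m+1}\le P(|v^m|+a^m)$, and \eqref{vb} follows by induction.
\end{proof}

We now introduce
\[
y=\frac{2\e-u}{3\e}\in[0,\tfrac43],\qquad Y_k=\sum_{j\le k}y_j,\qquad
\zeta_k=-\sum_{j\le k}v_j .
\]
These sums are finite, since $U^m_k=(2\e,0)$ for $k<0$. Similarly $u^m_k=u_+$ for
$k\ge K_0+m$, so $y^m_k\ge2/3$ there. From \eqref{cubic} and \eqref{uv},
\begin{align}
Y^{m+1}&=Y^m-\sigma y^m-E^m,\qquad
E=by(1-y)^2+\frac\theta{3\e}S(u,v)\ge0,\label{Y}\\
\zeta^{m+1}&=P\zeta^m+\theta G(u^m).\label{zeta}
\end{align}
The bound on the $u$-derivative of $h-\theta S$ shows that $\sigma y+E\le y$.

\subsection{Estimate on the position of the shock}

Define
\[
\rho(Y)=(1+Y)\Bigl(1+\frac Y{4T}\Bigr)^{-4},\qquad
\phi(Y)=\int_Y^\infty\rho,\qquad \Lambda=\phi(0),
\]
and
\[
I^m=\sum_{k\ge0}\phi(Y^m_k),\qquad D^m=\sum_k\rho(Y_k^m)E_k^m .
\]
Both series converge. The ratio $I^m/\Lambda$ is an averaged position of the shock.

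\begin{lemma}\label{virial}
For all $m\ge0$, we have $I^{m+1}-I^m\ge\sigma\Lambda+cD^m-C\log T$.
\end{lemma}

\begin{proof}
We omit the index $m$. The weight satisfies $|\rho'|\le C\rho/(1+Y)$ and
$|\rho''|\le C\rho/(1+Y)^2$. In particular it varies by a bounded factor on intervals
of length $4/3$. The intervals $[Y_k-y_k,Y_k]$ tile $[0,\infty[$. So the numbers
$e_k=y_k\rho(Y_k)(1+Y_k)^{-2}$ satisfy
\[
\sum_ke_k\le C\int_0^\infty\frac{\rho(Y)}{(1+Y)^2}\,dY\le C\log T .
\]
By the same tiling and \eqref{Y},
\[
I^{m+1}-I^m-\sigma\Lambda
=\sum_k\int_{Y_k-\sigma y_k-E_k}^{Y_k-\sigma y_k}\rho
+\sum_k\Bigl(\int_{Y_k-\sigma y_k}^{Y_k}\rho-\sigma\int_{Y_k-y_k}^{Y_k}\rho\Bigr).
\]
The first sum is at least $cD^m$. By Taylor's formula, the terms of the second are
$\frac12\sigma(1-\sigma)y_k^2\rho'(Y_k)+O(e_k)$. Write $y^2=y-y(1-y)$. On the one hand,
\[
\sum_ky_k\rho'(Y_k)=\int_0^\infty\rho'+O\Bigl(\sum_ke_k\Bigr)=O(\log T).
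\]
On the other hand, for every $\eta>0$, Young's inequality gives
\[
|y_k(1-y_k)\rho'(Y_k)|\le\eta\,\rho(Y_k)E_k+C\eta^{-1}e_k .
\]
It suffices to take $\eta$ small.
\end{proof}

\subsection{Estimate on the emitted oscillations}

The next lemma is the core of the proof. Note that $A\gg\log T$.

\begin{lemma}\label{key}
If $\omega$ is small enough, then $D^m+D^{m+T}\ge A$ for every $m\ge0$.
\end{lemma}

\begin{proof}
Suppose that $D^{m_0}\le A$. In this proof we translate the indices so that $m_0=0$
and so that $k=0$ is the first index with $u^0_k\le0$. Lemma \ref{apriori}, \eqref{Y} and
\eqref{zeta} are unaffected. We have to show that $D^T\ge A$.

\medskip\noindent\emph{Step 1. Comparison with the scalar scheme.}
For $Y\le4T$ we have $\rho(Y)\ge(1+Y)/16$. Hence
\[
\sum_{k:\ Y^0_k\le4T}(1+Y^0_k)\,y^0_k\,(1-y^0_k)^2\le CA .
\]
For $k<0$ we have $y^0_k<2/3$. Since the steps of $Y^0$ are at most $4/3$ and
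$A\ll T$, it follows that
\begin{equation}\label{left}
Y^0_{-1}=\sum_{k<0}y^0_k\le CA .
\end{equation}
For $0\le k\le2T$ we have $y^0_k\ge2/3$ and $\frac23(k+1)\le Y^0_k\le4T$. So
$\sum_{k=0}^{2T}(k+1)(1-y^0_k)^2\le CA$, and the Cauchy--Schwarz inequality gives
\[
\sum_{k=0}^{2T}|1-y^0_k|\le C\sqrt{A\log T}\le CA .
\]
Thus $|Y^0_k-k^+|\le CA$ for $k\le2T$.

Let $Z^0$ coincide with $Y^0$ for $k\le2T$ and have slope $1$ beyond. It satisfies the
assumptions of Lemma \ref{slow}, and $(w^0)^+$ is nonincreasing. By \eqref{Y},
\eqref{mono} and \eqref{range}, for $0\le m\le T$ and $k\le2T$,
\begin{equation}\label{comp}
|Y^m_k-Z^m_k|+|u^m_k-w^m_k|\le CT\omega^{2+3\kappa}=o(1).
\end{equation}

If $w^m_k>0$, then $\nabla Z^m_j<2/3$ for all $j\le k$. If $w^m_k<\frac32\e_n$, then
$\nabla Z^m_j\ge1/6$ for all $j\ge k$. In view of \eqref{near}, there is therefore a
constant $C_1$ such that, for $0\le m\le T$,
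\begin{equation}\label{loc}
w^m_k\le0\ \text{ if }k\ge\sigma m+C_1A,\qquad
w^m_k\ge\tfrac32\e_n\ \text{ if }k\le\sigma m-C_1A .
\end{equation}
By \eqref{comp} and the monotonicity of $(u^m)^+$, we deduce that
\begin{equation}\label{locG}
u^m_k\le o(1)\ \text{ if }k\ge\sigma m+C_1A,\qquad
G_n(u^m_k)=0\ \text{ if }|k-\sigma m|\ge C_1A .
\end{equation}

\medskip\noindent\emph{Step 2. The source is switched on and off.}
Let $\ell\in q\Z$ lie between $3C_1A/\omega$ and $4C_1A/\omega$, so that $\ell\ll R$. Fix
an integer $m_1\in[T-2R,T-R]$. Put $k_1=\lceil\sigma m_1+C_1A\rceil$ and
\[
a_i=w^{m_1+qi}_{k_1+pi}.
\]
By \eqref{res} and \eqref{loc}, $a_0\le0$ and $a_{\ell/q}\ge\frac32\e_n$. By \eqref{per},
$|a_{i+1}-a_i|\le C\omega$. Hence $a_i$ passes within $C\omega$ of each of the two values
$\e_n$ and $\e_n+5r$. Let $m_{\rm on},m_{\rm off}\in[m_1,m_1+\ell]$ be corresponding
times $m_1+qi$.

If $m=m_1+qi$ and $|m-m_{\rm on}|\le c/\omega$, then $|a_i-\e_n|\le r/2$. By
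\eqref{comp},
\begin{equation}\label{on}
\max_kG_n(u^m_k)=\gamma_n\qquad
\text{if }|m-m_{\rm on}|\le c/\omega\text{ and }m\in m_1+q\Z .
\end{equation}
If instead $|m-m_{\rm off}|\le c/\omega$, then $4r\le a_i-\e_n\le6r$. We apply Lemma
\ref{sep} to $Z^m$, which \eqref{per} allows. It shows that all the other values of $w$ at
the times $m,\dots,m+q-1$ are at distance more than $6r$ from $\e_n$. With \eqref{comp}
and \eqref{locG} we obtain, after decreasing $c$,
\begin{equation}\label{off}
G_n(u^m_k)=0\qquad\text{for all $k$ and all $m$ with }|m-m_{\rm off}|\le c/\omega .
\end{equation}

\medskip\noindent\emph{Step 3. Splitting of $\zeta$.}
The operator $P^N$ is the convolution with the binomial law $\pi_N$ of parameters
$(N,\mu)$. For $N\ge1$ and any fixed $C$, Stirling's formula and Hoeffding's inequality give
\begin{equation}\label{bin}
\begin{gathered}
\sup_j\pi_N(j)=O(N^{-1/2}),\qquad
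\pi_N(j)\ge cN^{-1/2}\ \text{ if }|j-\mu N|\le C\sqrt N\text{ and $N$ is large},\\
\sum_{|j-\mu N|\ge d}\pi_N(j)\le2e^{-2d^2/N}.
\end{gathered}
\end{equation}
By \eqref{zeta}, \eqref{range} and $T\omega^3=o(1)$,
\begin{equation}\label{split}
\zeta^T=P^T\zeta^0+\zeta^{\rm new}+o(1),\qquad
\zeta_k^{\rm new}=\theta\sum_{m=0}^{T-1}\sum_j\pi_{T-1-m}(k-j)\,G_n(u^m_j).
\end{equation}

The first term has been smoothed by the damping. Indeed, its difference is $-P^Tv^0$, and
$|v^0|\le3\e y^0$ by \eqref{vb}. We separate the contributions of $j<0$ and $j\ge0$, and use
\eqref{left}, \eqref{bin} and $\mu-\sigma\ge c$. This gives
\begin{equation}\label{old}
|\nabla P^T\zeta^0|_k\le CAT^{-1/2}+Ce^{-cT}\le CA\,\omega^{1+\kappa/2}
\qquad\text{for }k\le\sigma T+3R .
\end{equation}

For the second term, let
\[
k(m_*)=\lfloor\sigma m_*+\mu(T-m_*)\rfloor ,\qquad m_*\in[m_1,m_1+\ell].
\]
This is the point reached at time $T$ by a $v$-wave leaving the shock at time $m_*$. If
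$G_n(u^m_j)\ne0$, then \eqref{locG} shows that
\[
k(m_*)-j-\mu(T-1-m)=(\mu-\sigma)(m-m_*)+O(A).
\]
Note that $R/2\le T-m_*\le2R$ and $A\ll\sqrt R\ll1/\omega$. For $m_*=m_{\rm on}$, by
\eqref{on} and \eqref{bin}, at least $c\sqrt R$ terms of the sum in \eqref{split} exceed
$c/\sqrt R$. All the others are nonnegative. Hence
\[
\zeta^{\rm new}_{k(m_{\rm on})}\ge c .
\]
For $m_*=m_{\rm off}$, only the times with $|m-m_*|\ge c/\omega$ contribute, by \eqref{off}.
Since $T-m\le2R+|m-m_*|$, \eqref{bin} gives
\[
\zeta^{\rm new}_{k(m_{\rm off})}\le CT\exp(-c\,\omega^{-\kappa})=o(1).
\]

Let $J(m_1)$ be the set of integers in $]k(m_1+\ell),k(m_1)]$. It has at most $CA/\omega$
elements. By \eqref{old}, $P^T\zeta^0$ varies by at most $CA^2\omega^{\kappa/2}=o(1)$ across
it. Therefore
\begin{equation}\label{osc}
\sum_{k\in J(m_1)}|v^T_k|\ge
\bigl|\zeta^T_{k(m_{\rm on})}-\zeta^T_{k(m_{\rm off})}\bigr|\ge c .
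\end{equation}

\medskip\noindent\emph{Step 4. Lower bound on $D^T$.}
For $k\in J(m_1)$ we have $cR\le k-\sigma T\le2R$. By \eqref{near} and \eqref{comp},
$\rho(Y_k^T)\ge cR$, and by \eqref{locG}, $y_k^T\ge1/2$. If $\chi(u^T_k/\e_n)\ne1$, then
$|u_k^T+\e|\ge\e_n/4$, so that $E^T_k\ge by^T_k(1-y^T_k)^2\ge c$. Otherwise we use
$E\ge cS_n$ and \eqref{def}. In both cases
\[
E_k^T\ge c\,\omega^{2-3\kappa}\min\bigl(|v^T_k|^2,\omega^{6\kappa}\bigr).
\]
We claim that
\[
\sum_{k\in J(m_1)}\min\bigl(|v^T_k|^2,\omega^{6\kappa}\bigr)\ge c\,\omega/A .
\]
This is clear if one of the minima equals $\omega^{6\kappa}$, because $6\kappa<1$. If none does,
it follows from \eqref{osc} and the Cauchy--Schwarz inequality.

Finally, let $m_1$ run through $[T-2R,T-R]$ with step $\ell$. This yields at least $cR\omega/A$
disjoint sets $J(m_1)$. Thus
\[
D^T\ge c\cdot\frac{R\omega}A\cdot R\cdot\omega^{2-3\kappa}\cdot\frac\omega A
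=\frac{c\,\omega^{-\kappa}}{A^2}\ge A
\]
for small $\omega$.
\end{proof}

\subsection{Divergence from the vanishing viscosity solution}

We return to the indices of \eqref{data}. Lemma \ref{key} gives
$\sum_{m<N}D^m\ge A(N-2T)/2$. Summing Lemma \ref{virial} and using $A\gg\log T$, we obtain,
for small $\omega$,
\[
I^N\ge(\sigma\Lambda+1)N-C_\omega\qquad\text{for all }N\ge0 .
\]
Set $\sigma'=\sigma+1/(2\Lambda)$ and $k=\lfloor\sigma'N\rfloor$, and let $N\ge K_0$. For
$j\ge2N$ we have $y^N_j\ge2/3$, so $\sum_{j\ge2N}\phi(Y^N_j)\le C_\omega$. Since $\phi(Y^N_j)$
is nonincreasing in $j$,
\[
I^N\le\Lambda\sigma'N+2N\phi(Y_k^N)+C_\omega .
\]
It follows that $\phi(Y^N_k)\ge1/4-C_\omega/N$. For large $N$ this bounds $Y^N_k$, because $\phi$
tends to zero at infinity. For the remaining $N$ we use $Y^N_k\le\frac43(k+1)$. Put
$U_-=(2\e,0)$. By \eqref{vb}, $|U-U_-|\le6\e y$, and we conclude that
\begin{equation}\label{final}
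\sum_{j\le\sigma'N}|U^N_j-U_-|\le C_\omega\qquad\text{for all }N\ge K_0 .
\end{equation}

Now let the scheme, $\lambda$ and $\delta$ be given; we may assume that $\delta$ is small. Choose
$n\ge n_0$ with $\e_n\le\lambda\le\frac12-\e_n$ and $10\e_n\le\delta$. Then choose $\e$ and $p$
so that \eqref{res} holds with $\omega=\omega_n$. The physical speed corresponding to $\sigma'$ is
\[
s'=1+3\e^2+\frac1{2\Lambda\theta},
\]
which does not depend on $u_+$. We take
\[
U_+=(u_+,0),\qquad u_+=-\e+\eta,\qquad 0<\eta<\e,\qquad \eta^2<\frac1{2\Lambda\theta}.
\]

For $u_+\le u<2\e$, put
\[
s(u)=1+3\e^2+(u+\e)^2,\qquad v(u)=\frac{G(u)}{s(u)-2}.
\]
By \eqref{supp}, $S(u,v(u))=0$. It follows that $(u,v(u))$ is the first Hugoniot curve of $U_-$ and
that $s(u)$ is the shock speed along it. The curve reaches $U_+$ with the speed
\[
s=1+3\e^2+\eta^2<s' .
\]
We have $s(u)>s$ for $u_+<u<2\e$, which is the strict Liu condition. The strict Lax condition also
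holds:
\[
\lambda_1(U_+)=1+3u_+^2<s<1+12\e^2=\lambda_1(U_-)<\lambda_2 .
\]
So (i) follows from Theorem \ref{thBB}.

The discretized Riemann datum satisfies \eqref{data} with $K_0=0$; for \eqref{LF} this is true on both
sublattices. Lemma \ref{apriori} gives $|U_\Delta|\le4\e\le\delta$, and \eqref{final} gives
\eqref{fast}. This proves (ii) and Theorem \ref{main}. \qed

\section{Proof of Corollary \ref{smooth}}

Let $U_\pm$, $s$ and $s'$ be as in Section 2.6, with $\delta/10$ in place of $\delta$. Let
$\widetilde U_0=(u_0,0)$, where $u_0$ is smooth and nonincreasing, equal to $2\e$ for $x\le0$ and to
$u_+$ for $x\ge1$. By \eqref{stab}, the $L^1$ distance from $\Sigma_t\widetilde U_0$ to the shock of
speed $s$ is bounded uniformly in $t$.

The cell averages of $\widetilde U_0$ satisfy \eqref{data} with $K_0\le1/\Delta x+2$. Since
$\lambda<1/2$, estimate \eqref{final} shows that the corresponding numerical solution
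$\widetilde U_\Delta$ satisfies \eqref{fast} for $t\ge1$ and small $\Delta x$. Hence
\[
\liminf_{\Delta x\to0}\int_{st}^{s't}
|\widetilde U_\Delta(t)-\Sigma_t\widetilde U_0|\,dx\ge(s'-s)\,|U_+-U_-|\,t-C .
\]
Fix $t$ so large that the right-hand side is positive. We obtain $U_0$ by cutting off $\widetilde U_0$
smoothly and monotonically outside a large interval; then $TV(U_0)\le\delta$. The schemes have
propagation speed at most $1/\lambda$, and $\Sigma_t$ has finite propagation speed by \eqref{stab}. If
the interval is large enough, neither solution is changed on $[st,s't]$ at time $t$. \qed

\end{document}
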